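\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\bd}{\partial}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
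\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[The $U(N)$ Floer cohomology of $\Sigma\times S^1$]{Ring structure of the $U(N)$ Floer cohomology of $\Sigma\times S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find explicit generators and relations for the $U(N)$ instanton Floer cohomology of $\Sigma\times S^1$, for every rank $N\geq 2$, every degree coprime to $N$ and every genus $g\geq1$. The relations say that a deformation of Mumford's generating series is a function on the Seiberg--Witten curve of $SU(N)$. We determine the spectrum of the ring. In particular, the eigenvalue conjecture of Daemi and Xie is false for all $g\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix coprime integers $0<d<N$ and a compact Riemann surface $\Sigma=\Sigma_g$ of genus $g\geq1$. Write $\cN_g$ for the moduli space of stable bundles on $\Sigma$ of rank $N$ with a fixed determinant of degree $d$. Two rings are attached to these data, both taken with complex coefficients.

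\begin{itemize}
\item $H^*(\cN_g)$ is the ordinary cohomology. It is generated by the K\"unneth components of the Chern classes of the universal bundle \cite{AB}. The even generators are denoted by $\alpha_r,\beta_r$, for $2\leq r\leq N$. Earl and Kirwan \cite{EK} gave a complete set of relations, using destabilizing subbundles of all ranks.

\item $HF_g^*$ is the $U(N)$ instanton Floer cohomology of $\Sigma\times S^1$ \cite{KM1,DX}, for the bundle with $c_1$ dual to $d[S^1]$, with the pair of pants product. It is a deformation of $H^*(\cN_g)[\varepsilon]/(\varepsilon^N-1)$.
\end{itemize}

For $N=2$, Mu\~noz \cite{Mu} found a presentation of $HF^*_g$ (with $\varepsilon=1$) and computed its spectrum. For $N=3$, Daemi and Xie \cite{DX} produced eigenvalues from the invariants of algebraic surfaces. Together with their images under the symmetry given by the grading, these form a set $\mathcal E_g$ of $3(2g-1)^2$ points, all with $\beta_2^3=27$ and $\beta_3=0$.

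\begin{conj}[{\cite[conjecture 7.3]{DX}, see also \cite[section 2]{DIS}}]\label{conj:DX}
For $N=3$, the set of simultaneous eigenvalues of $(\alpha_2,\alpha_3,\beta_2,\beta_3)$ on $HF_g^*$ is $\mathcal E_g$.
\end{conj}

The strongest result known to us in higher rank is due to Daemi, Iida and Scaduto \cite{DIS}. They proved that, for $N=3$, every eigenvalue with $\beta_2^3=27$ and $\beta_3=0$ lies in $\mathcal E_g$, and they raised the problem of extending this to $N\geq4$. We know of no earlier presentation of $HF_g^*$ for any $N\geq3$.

Here we give a presentation of $HF_g^*$ for all $N$, $d$ and $g$ (theorem \ref{thm:main}). Ignoring the odd generators, it has the following meaning. Collect the $\beta_r$ into a polynomial $P(x)$ and the $\alpha_r$ into a polynomial $A(x)$. Then $A\,dx/y$ has to be the logarithmic differential of a rational function on the curve
$$y^2=P(x)^2-4(-1)^N,$$
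with prescribed norm and with poles bounded in terms of $g$. This determines the spectrum (corollary \ref{cor:spec}), extends the eigenvalue theorem of \cite{DIS} to all ranks (corollary \ref{cor:cheb}), and disproves conjecture \ref{conj:DX} for every $g\geq2$ (example \ref{ex:counter}).

The proof has three steps. Elementary modifications of bundles on $\Sigma\times\PP^1$ give the relations below the energy at which bubbling begins (section \ref{sec:floer}). A comparison with very large genus shows that there are no further corrections (section \ref{sec:rigid}). Hartogs' theorem then shows that these relations, which come only from line bundles, imply those of all ranks (section \ref{sec:pres}).

Several ideas are borrowed. Comparing Floer rings of different genera is the method of \cite{Mu}, where it is credited in part to Siebert and Tian. Kronheimer and Mrowka \cite{KM2} determined a singular instanton ring from a Mumford relation and its first correction. The curve above is the Seiberg--Witten curve of \cite{AF,KLYT}, whose role in higher rank Donaldson theory was predicted in \cite{MM}. Section \ref{sec:classical} adapts arguments of \cite{EK} and \cite{MO}.

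\section{Ring structure of $H^*(\cN_g)$}\label{sec:classical}

Throughout, \emph{degree} means half the cohomological degree. Let $\eta_k,\bar\eta_k$, $1\leq k\leq g$, be a symplectic basis of $H^1(\Sigma)$, with $\eta_k\bar\eta_k=\omega$ and $\int_\Sigma\omega=1$. For the universal bundle $E$, write
$$c_r\big(E\otimes(\det E)^{-1/N}\big)=\beta_r+\sum_k(\psi_r^k\eta_k+\bar\psi_r^k\bar\eta_k)+\alpha_r\omega,\qquad 2\leq r\leq N.$$
Let $\bA_g$ be the free graded commutative algebra on these components. Then $H_g:=H^*(\cN_g)=\bA_g/I_g$ for a homogeneous ideal $I_g$. Take a variable $x$ of degree $1$, denote $d/dx$ by $\bd$ or by a prime, and put
\begin{gather*}
P=x^N+\sum_r\beta_rx^{N-r},\qquad A=\frac dNP'+\sum_r\alpha_rx^{N-r},\\
\Psi_k=\sum_r\psi_r^kx^{N-r},\qquad \bar\Psi_k=\sum_r\bar\psi_r^kx^{N-r},\qquad \Gamma_k=\Psi_k\bar\Psi_k.
\end{gather*}
If $E$ is twisted rationally so that $c_1(E)=d\omega$, then $\sum c_r(E)x^{N-r}$ equals
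$$\mathbf P=P+\sum_k(\Psi_k\eta_k+\bar\Psi_k\bar\eta_k)+A\omega .$$

We introduce the deformed series at once; the classical ones are the case $\kappa=0$. Let $\kappa$ be a variable of degree $2$. Define Laurent series in $x^{-1}$ over $\bA_g[\kappa]$ by
\begin{equation}\label{eq:F}
\begin{gathered}
y=\sqrt{P^2-4\kappa^N}=x^N+\cdots,\qquad Y=\frac{P+y}2,\\
\frac{F'}F=\frac Ay+\frac{P}{y^3}\sum_k\Gamma_k,\qquad F=x^d+\cdots .
\end{gathered}
\end{equation}
Thus $Y+\kappa^N/Y=P$ and $F'/F=\int_\Sigma\log\mathbf Y$, where $\mathbf Y$ is $Y$ with $\mathbf P$ in place of $P$. Put $\theta_k=P'+\Gamma_k/y$. A \emph{word} is one of the $4^g$ expressions
\begin{equation}\label{eq:word}
h(y)=h_1\cdots h_g,\qquad h_k\in\{y,\ \Psi_k,\ \bar\Psi_k,\ \theta_k\}.
\end{equation}
The words arise as follows. For odd variables $\xi_k,\bar\xi_k$, put $\bxi=\sum(\xi_k\eta_k+\bar\xi_k\bar\eta_k)$ and $F(\xi)=F\exp\int_\Sigma(\bxi\log\mathbf Y+\bxi^2P'/2y)$. Then
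\begin{equation}\label{eq:gen}
y^gF(\xi)=F\prod_k\big(y-\xi_k\bar\Psi_k-\Psi_k\bar\xi_k-\xi_k\bar\xi_k\theta_k\big).
\end{equation}
With $\nabla_k=y\bd+\Gamma_kP/y^2$, direct calculation gives
\begin{equation}\label{eq:ident}
\begin{gathered}
\Psi_k\theta_k=P'\Psi_k,\qquad\bar\Psi_k\theta_k=P'\bar\Psi_k,\qquad\Psi_k\bar\Psi_k=y\theta_k-P'y,\\
\nabla_ky=P\theta_k,\qquad\nabla_k\Psi_k=\Psi_k'y,\qquad\nabla_k\bar\Psi_k=\bar\Psi_k'y,\\
\nabla_k\theta_k=P''y+\Psi_k'\bar\Psi_k-\bar\Psi_k'\Psi_k .
\end{gathered}
\end{equation}
These identities and the differential equation for $F$ persist when $y,F,F(\xi)$ are replaced by $-y,F^{-1},F(\xi)^{-1}$.

Now set $\kappa=0$, so that $y=Y=P$, and write $F_0$ for the resulting $F$. Let $\cL=\bA_g((x^{-1}))$, let $\Res$ be the coefficient of $x^{-1}$, and let $\cR=\bA_g[x,1/PP']\subset\cL$. Let $\bB\subset\bA_g[x]$ be generated by $x$ and all the generators other than the $\psi_N^k,\bar\psi_N^k$. Then $\bA_g[x]$ is the exterior algebra over $\bB$ on the $\Psi_k,\bar\Psi_k$. Put
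$$f_+=F_0/P,\qquad f_-=1/F_0,\qquad \cM^\pm=\sum_h\bB\,f_\pm h(\pm P),\qquad \cM_g=\cM=\cM^++\cM^-.$$
We write $\bd P$ for the operator $n\mapsto\bd(Pn)$.

\begin{lem}\label{lem:M}
The sum $\cR+\cR F_0+\cR F_0^{-1}$ is direct. The $f_\pm h(\pm P)$ form a $\bB$-basis of $\cM^\pm$, and $\cM^\pm$ is stable under $\bA_g[x]$ and $\bd P$. Moreover
$$\cM^\pm[1/P]=\bA_g[x,1/P]\,f_\pm,\qquad \cM^\pm[1/P']=\bA_g[x,1/P']\,T_\pm,$$
where $T_\pm=f_\pm\prod_k(P'\pm\Gamma_k/P)$.
\end{lem}

\begin{proof}
In a nontrivial relation among $1,F_0,F_0^{-1}$, take the terms of lowest order in the odd generators. They show that $F_0$ is algebraic when the odd generators vanish. But then $F_0=\prod(x-x_i)^{A(x_i)/P'(x_i)}$, the product being over the roots of $P$, and the exponents are irrational for very general $\alpha_r,\beta_r$. This proves the first claim. The words form a basis of $\bA_g[x,1/P]$ over $\bB[1/P]$, and the rest follows from \eqref{eq:ident}.
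\end{proof}

The series $F_0$ is Mumford's generating series. Let $L$ be a family of line bundles of degree $l$, with $c_1(L^{-1})=x+\bxi-l\omega$. By Grothendieck--Riemann--Roch, the Euler class of the index bundle, expanded in $x^{-1}$, is
\begin{equation}\label{eq:euler}
e(\RHom_\Sigma(L,E))=F_0(\xi)P^{1-g-l}.
\end{equation}
Indeed, both sides are monic with logarithmic derivative $\int_\Sigma\log\mathbf P(x+\bxi)+(1-g-l)P'/P$. Consider the spaces of nonzero maps $L\to E$ and $E\to L$ up to scale, with $L\in\Pic^l\Sigma$. They are virtual projective bundles. By the Segre class formula, and Serre duality in the second case, a polynomial $f(x,\xi)$ pushes forward from them to
\begin{align}
&\Res\int d\xi\ f\,F_0(\xi)^{-1}P^{g-1+l},\label{eq:sub}\\
-(-1)^{d+N(g-1-l)}&\Res\int d\xi\ f\,F_0(\xi)P^{g-1-l},\label{eq:quot}
\end{align}
respectively. Here $\int d\xi$ is integration over $\Pic^l\Sigma$. The first sign in \eqref{eq:quot} occurs because the hyperplane class there is $-x$.

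For subsheaves of higher rank we use a generating function. Let $\bv(x)$ be a general even polynomial of some degree $\geq3$ with values in $H^*(\Sigma)$. Its coefficients are indeterminates, odd for the $H^1$ components. Let $v$ be its $H^0$ component. Put
$$u=ze^{v'},\qquad B=P-u-\kappa^N/u,\qquad W=\int d\xi\ y^gF(\xi)^{-1}\exp\int_\Sigma\bv(x+\bxi),$$
\begin{equation}\label{eq:Phi}
\Phi_r=\sum_{K\subset\{1,\dots,N\},\ |K|=r}\ \prod_{i\in K}\frac{W(x_i)}{B'(x_i)}\prod_{i,j\in K,\ i\ne j}(x_i-x_j)^{1-g}.
\end{equation}
Here $x_1,\dots,x_N$ are the roots of $B$, taken as power series in the coefficients of $v$ over the Laurent series in $z^{-1/N}$. By symmetry $\Phi_r=\sum_{l\in\ZZ}\Phi_{r,l}z^{-l}$, with $\Phi_{r,l}\in\bA_g[\kappa][[\bv]]$.

\begin{prop}\label{prop:classical}
\begin{enumerate}
\item The Taylor coefficients in $\bv$ of the $\Phi_{r,l}|_{\kappa=0}$, for $0<r<N$, $Nl>rd$ and $\bv$ of arbitrary degree, generate $I_g$.
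\item $\Res\cM_g\subset I_g$. Equality holds in degrees $\leq N(g-1)$, and in all degrees if $N\leq3$.
\end{enumerate}
\end{prop}

\begin{proof}
We work on the stack of all bundles of rank $N$ and degree $d$. Its cohomology is freely generated by $\bA_g$ and the components of $c_1$ of positive degree. Setting the latter to zero in the cohomology of the stable locus gives $H_g$ \cite{AB}. Let $f$ be a polynomial in the K\"unneth components of the Chern classes of a subsheaf $L\subset E$ of rank $r$ and degree $l$. Let $Q_{r,l}(f)$ be its virtual push-forward from the relative Quot scheme. For $Nl>rd$ this class vanishes on the stable locus.

Stratify the unstable locus by the slope and rank $(l/r,r)$ of the maximal destabilizing subsheaf, ordered lexicographically. Over the open substack where this pair is at most $(l/r,r)$, the Quot scheme is the closed stratum $(l/r,r)$ itself. It is smooth of the expected codimension $r(N-r)(g-1)+Nl-rd$. Its cohomology is generated by the classes of $L$ and $E$, by \cite{AB}. Only finitely many strata matter in each degree. So the Gysin sequences show that the $Q_{r,l}(f)$ with $Nl>rd$ generate $I_g$.

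For $r=N-1$ we may use instead the space of nonzero maps from $E$ to a line bundle of degree $d-l\leq0$, which has the same description over that open substack. By \eqref{eq:gen}, \eqref{eq:sub} and \eqref{eq:quot}, the relations so obtained for $r=1$ and $r=N-1$ generate $\Res\cM_g$. For $2\leq r\leq N-2$ we have $r(N-r)\geq N$. This proves (2).

Let $-\bx_i$ be the Chern roots of $L$. The Taylor coefficients of $f_\bv=\exp\int_\Sigma\sum_i\bv(\bx_i)$ span all the polynomials $f$. So (1) follows from
\begin{equation}\label{eq:VI}
\sum_l(-1)^{(r-1)l}Q_{r,l}(f_\bv)\,z^{-l}=\Phi_r|_{\kappa=0}.
\end{equation}
It suffices to check this on split bundles $E=\bigoplus M_i$, for all degrees $(\deg M_i)$, equivariantly for the diagonal torus. Indeed, these restrictions are jointly injective, since the map from roots to coefficients of $\mathbf P$ is generically \'etale and the integer degrees are Zariski dense.

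Apply virtual localization \cite{GP}. The fixed points are the subsheaves $L=\bigoplus_{i\in K}L_i$ with $L_i\subset M_i$. Put $\bx_i=x_i+\bxi_i-l_i\omega$. The virtual tangent space is $\RHom(L,E)-\RHom(L,L)$. By the rank one case of \eqref{eq:euler},
$$e(\RHom(L_i,L_j))\,e(\RHom(L_j,L_i))=(-1)^{l_i-l_j}\big((x_i-x_j)(x_j-x_i)\big)^{1-g}.$$
The signs multiply to $(-1)^{(r-1)l}$. So the contribution of $K$ and $(l_i)$ to the left side of \eqref{eq:VI} is the residue of
$$\prod_{i\in K}\frac{W(x_i)}{P(x_i)}\Big(\frac{P(x_i)}{u(x_i)}\Big)^{l_i}\prod_{i\neq j}(x_i-x_j)^{1-g},$$
where $x_i$ runs over a small circle about the root of $P$ belonging to $M_i$. This vanishes if some $l_i$ exceeds a large constant $c$. For small $z$, the sum over $l_i\leq c$ turns the $i$-th factor into $(P/u)^cW/(P-u)$. Its only pole inside the circle is the root of $B=P-u$, with residue $W/B'$. This gives \eqref{eq:VI} for small $z$. On split bundles $F_0$ is rational in $x$, so each Taylor coefficient of \eqref{eq:Phi} is rational in $z$. On the left side it is a Laurent polynomial. Hence the expansions at $z=\infty$ agree too.
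\end{proof}

\section{Ring structure of $HF_g^*$}\label{sec:floer}

Let $X=\Sigma\times\PP^1$ and $w_n=d[\PP^1]+n[\Sigma]$. We use the $U(N)$ Donaldson invariants $D_{X,w}$ \cite{Kr,DX} for a product metric in which $\PP^1$ has a long neck. Besides the functoriality of Floer cohomology under cobordisms, we need the following facts.

\begin{prop}[{\cite[section 3]{DX}, see also \cite[section 2]{DIS}}]\label{prop:DX}
The ring $HF_g^*$ has dimension $N\dim H_g$ and a cohomological grading modulo $4N$. The relative invariants of $\Sigma\times D^2$ give a ring epimorphism $\bA_g[\varepsilon]\to HF_g^*$. The element $\varepsilon$, which adds $[\Sigma]$ to $c_1$, has cohomological degree $-4d$, and $\varepsilon^N=1$. There is a nondegenerate pairing with $\langle\varepsilon^na,\varepsilon^{n'}b\rangle=D_{X,w_{n+n'}}(ab)$ for $a,b\in\bA_g$.
\end{prop}

Let $q$ be the power of $\varepsilon$ with $\varepsilon=q^{-d}$, and put
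$$\kappa=(-1)^Nq.$$
We also regard $q$ as a variable of degree $2$. Let $J_g\subset\bA_g[q]$ be the ideal spanned by the homogeneous elements which vanish in $HF_g^*$, and let $V_g=\bA_g[q]/J_g$. Because of the grading, $HF_g^*=V_g/(q^N-1)$.

The \emph{level} of a bundle on $X$ with $c_1=w_n$ is $k=Nc_2-(N-1)c_1^2/2$, so $k\equiv dn\pmod N$. Let $D_k$ be the Donaldson invariant of level $k$, and extend $D=\sum_{k\geq0}q^kD_k$ linearly over $\CC[q]$. The moduli space of level $0$ is $\cN_g$, and $D_0=\pm\int_{\cN_g}$.

\begin{lem}\label{lem:flat}
$V_g$ is a free $\CC[q]$-module and $V_g/qV_g=H_g$. If $q^j$ divides $D(ab)$ for all $b$, then $a\in q^jV_g$.
\end{lem}

\begin{proof}
As $q$ is invertible in $HF_g^*$, the graded module $V_g$ is torsion free. So it is free, of rank $\dim HF_g^*/N=\dim H_g$. A homogeneous $a$ lies in $J_g$ if and only if $D(ab)=0$ for all $b$. By Poincar\'e duality, the reduction of $J_g$ modulo $q$ lies in $I_g$. It equals $I_g$ by the rank count. The pairing $D(ab)$ is thus perfect modulo $q$, which gives the last claim.
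\end{proof}

The next lemma refines the inclusion $J_{g+1}\subset J_g$ of \cite{Mu}, by keeping one of the two curves of the extra handle.

\begin{lem}\label{lem:handle}
Setting $\bar\psi_r^{g+1}=0$ for all $r$ maps $J_{g+1}$ into $J_g\otimes\Lambda(\psi_2^{g+1},\dots,\psi_N^{g+1})$.
\end{lem}

\begin{proof}
Let $U=(\Sigma_g\times D^2)\,\#\,(S^1\times S^3)$. Add to $\Sigma_g$ a thin tube running once along the new circle. This embeds $\Sigma_{g+1}$ in $U$, homologous to $\Sigma_g$ and with trivial normal bundle. One curve of the new handle is the new generator of $H_1(U)$, and the other bounds. The relative invariant $\phi(U,a)\in HF_g^*$ of $a\in\bA_{g+1}[q]$ factors through $HF_{g+1}^*$, so it vanishes on $J_{g+1}$. It is also $\bA_g[q]$-linear.

We use the usual formula for a $1$-handle, $\phi(U,\prod_r\psi_r^{g+1})=c\cdot1$ with $c\neq0$. To see it, pinch the connected sum neck. By dimension counting, the limit consists of an isolated irreducible instanton on $\Sigma_g\times D^2$ and a flat connection on $S^1\times S^3$. All such flat connections are unobstructed. So the moduli space has one copy of the space $SU(N)$ of framed flat connections for each isolated instanton. The $\psi_r^{g+1}$ restrict to the primitive generators of $H^*(SU(N))$, and their product has nonzero integral.

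Write the image of a homogeneous $a\in J_{g+1}$ as $\sum_Sa_S\psi_S$, over $S\subset\{2,\dots,N\}$. Suppose that $S$ is minimal with $a_S\notin J_g$. Then $0=\phi(U,a\psi_{S^c})=\pm c\,a_S$, a contradiction.
\end{proof}

We now define the proposed relations. Consider pairs $t=(t_+,t_-)$ of Laurent series over $\bA_g[\kappa]$, thought of as expansions at the two points at infinity of the curve $y^2=P^2-4\kappa^N$. Let $y$ act on pairs as $(y,-y)$, so that $Y$ acts as $(Y,\kappa^N/Y)$. Put $\Res t=\Res(t_++t_-)$. For each word $h$ let
$$t_h=\frac1y\big(Fh(y),\,-\kappa^dF^{-1}h(-y)\big),\qquad
t_h^*=\frac1y\big(-\kappa^{N-d}Y^{-1}Fh(y),\ YF^{-1}h(-y)\big),$$
where in these two formulas $1/y$ multiplies both entries. Let $\cT_g$ be the $\bB[\kappa]$-span of these pairs.

\begin{lem}\label{lem:T}
$\cT_g$ is stable under $\bA_g[x]$, $y$ and $\bd y$. Reduction modulo $\kappa$ identifies $\cT_g/\kappa\cT_g$ with $\cM^+\oplus\cM^-$, and $\bd y$ with $\pm\bd P$ on $\cM^\pm$.
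\end{lem}

\begin{proof}
We have $Yt_h=Pt_h+\kappa^dt_h^*$ and $Yt_h^*=-\kappa^{N-d}t_h$. This gives stability under $y=2Y-P$. The other stabilities follow from \eqref{eq:F}, \eqref{eq:ident} and $yY'=P'Y$. The generators reduce to the basis of lemma \ref{lem:M}.
\end{proof}

\begin{prop}\label{prop:hecke}
The image of $\Res\cT_g$ in $V_g$ lies in $q^NV_g$.
\end{prop}

\begin{proof}
Since $\PP^1$ is large and $(N,d)=1$, a bundle of bounded level is stable exactly when it is stable on the generic fibre $\Sigma$, and there are no strictly semistable bundles. By Donaldson's theorem these stable bundles, with fixed determinant, form the instanton moduli space $M_k$ \cite[chapter 6]{DK}. Their level is nonnegative by Bogomolov's inequality. A bubble lowers the level by $N$, so $M_k$ is compact for $k<N$. For such $k$, the invariant $D_k$ is therefore evaluation on the localized Euler class \cite[proposition 14]{Br} of the equation $\bar\bd^2=0$, taken modulo the complex gauge group.

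Recall that the standard orientation \cite{Do,Kr} is defined from the reducible bundle $\det E\oplus\CC^{N-1}$ by adding instantons. It differs from the complex orientation by conjugating $N-1$ copies of the Dolbeault index of $(\det E)^{-1}$. Up to a sign independent of $k$, the difference is
$$(-1)^{(N-1)(w_n^2+K_X\cdot w_n)/2}=(-1)^{(N-1)n(d+g-1)}=(-1)^{(N-1)gk}.$$

Fix a fibre $\Sigma_0$, let $l\in\{0,1\}$, and put $e=d-Nl$. Suppose that $k<N$ and $k-e<N$. Let $Z^+$ be the space of $E\in M_k$, $L\in\Pic^l\Sigma_0$ and nonzero maps $\varphi:E|_{\Sigma_0}\to L$ up to scale. Let $Z^-$ be the analogous space of $E'\in M_{k-e}$ and maps $L\to E'|_{\Sigma_0}$. If $\varphi$ has $j$ zeros, then the bundle $\ker(E\to L)$ is stable on the generic fibre and has level $k-e-Nj$. Hence $j=0$. Dually, the maps in $Z^-$ have no zeros. The normal bundle of $\Sigma_0$ is trivial, so the elementary modification $E'=\ker(E\to L)$ identifies $Z^+$ with $Z^-$. It preserves the classes in $\bA_g$, which can be computed on another fibre, and it preserves $x$ and $\xi$.

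We claim that it also preserves the localized Euler classes of the equations $\bar\bd^2=0$, $\bar\bd\varphi=0$, with their complex orientations. The linearized problem for $Z^+$ computes the hypercohomology of the surjection
$$\End_0E\oplus\mathcal O_{\Sigma_0}\longrightarrow \mathcal Hom(E|_{\Sigma_0},L).$$
So its kernel and cokernel are $H^1(\cK)$ and $H^2(\cK)$, where $\cK=\End_0E\cap\End_0E'$ is locally free. The same sheaf governs $Z^-$. Fix a closed tubular neighbourhood $\Delta$ of $\Sigma_0$. By Serre duality and the identity theorem, every class in $H^2(\cK)$ is represented by a $(0,2)$-form supported outside $\Delta$. Near the compact set $Z^+$, choose a finite rank bundle $O$ of such smooth forms which maps onto the cokernels. The equations $\bar\bd^2\in O$, $\bar\bd\varphi=0$ then define a finite dimensional manifold $U^+$. By definition, the class of $Z^+$ is the localized Euler class of the section $\bar\bd^2$ of $O$ over $U^+$.

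The operators in $U^+$ are integrable over $\Delta$, and $\varphi$ is holomorphic and onto. So the elementary modification can be made on all of $U^+$, and it does not change the form $\bar\bd^2$. Along $Z^+$ it induces the identity on $H^1(\cK)$ and commutes with the maps $O\to H^2(\cK)$. After shrinking $U^+$, it is thus an embedding into the configuration space of $Z^-$. Extend $O$ from the image to a neighbourhood. The resulting manifold $U^-$ contains the image of $U^+$ and has the same dimension, so the two agree near $Z^-$. The bundles, sections and complex orientations agree as well. This proves the claim.

Now integrate $f(x,\xi)\,b$, with $b\in\bA_g$, over $Z^+=Z^-$, using \eqref{eq:sub} and \eqref{eq:quot}. Put $R^\pm=\Res\int d\xi\,f\,F_0(\xi)^{\pm1}P^{g-1\mp l}$. In the standard orientations we get
$$D_k(R^+b)+(-1)^{e+N(g-1)+(N-1)ge}D_{k-e}(R^-b)=0.$$
Since $e$ is odd when $N$ is even, the sign equals $(-1)^{g-1+Ne}$. By lemma \ref{lem:flat}, $q^NV_g$ contains $R^+-(-1)^g\kappa^dR^-$ for $l=0$, and $R^--(-1)^g\kappa^{N-d}R^+$ for $l=1$. Modulo $\kappa^N$ we have $y=Y=P$ and $F=F_0$. So by \eqref{eq:gen}, these elements span the $\Res(x^jt_h)$ and the $\Res(x^jt_h^*)$ modulo $q^N$.
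\end{proof}

\section{The deformed Mumford relations}\label{sec:rigid}

The aim of this section is to prove that $\Res\cT_g\subset J_g$ for all $g$. Assume that this fails. Let $s$ be the largest integer such that $\Res\cT_g$ maps into $\kappa^sV_g$ \emph{for every} $g\geq1$. Then $s\geq N$ by proposition \ref{prop:hecke}. By lemmas \ref{lem:flat} and \ref{lem:T}, $\kappa^{-s}\Res$ induces $\bA_g$-linear maps
$$\rho_g:\cM_g\longrightarrow H_g$$
of degree $1-2s$, not all zero. They have three properties.
\begin{enumerate}
\item[(a)] $\rho_g$ vanishes on the image of $\bd P$.
\item[(b)] $\rho_g$ is equivariant for $\mathrm{Sp}(2g,\ZZ)$.
\item[(c)] After setting $\bar\psi_r^{g+1}=0$ for all $r$, the map $\rho_{g+1}$ becomes $\rho_g\otimes\mathrm{id}_\Lambda$.
\end{enumerate}
The first holds because a derivative has no residue. The second follows from \eqref{eq:gen} and diffeomorphism invariance. The third follows from lemma \ref{lem:handle}, because the substitution turns each generator of $\cT_{g+1}$ into $y$, $\Psi_{g+1}$, $0$ or $P'$ times a generator of $\cT_g$.

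Until the proof of theorem \ref{thm:relations}, assume $N\geq3$ and fix $g$. The lowest degree occurring in $\cM=\cM_g$ is $\delta=g(N-1)-\max(d,N-d)$, and
\begin{equation}\label{eq:degT}
\deg T_\pm\leq\delta+N-2 .
\end{equation}
Let $\cS=\sum_{k\geq0}\bd^k\cM\subset\cM[1/P]$. This is an $\bA_g[x]$-module, $\Res\cS\subset I_g$, and $\cS[1/P']\cap\cR=0$ by lemma \ref{lem:M}. Let $\cS_e$ be the degree $e$ part of $\sum_{0\leq k\leq e-\delta}\bd^k\cM$. It is finite dimensional, and it is zero for $e<\delta$.

We shall lift $\rho_g$ to $\cL$ by passing to genus $G=g+m$ with $m$ large. Let $a\in\bA_G$ and $K\subset\{g+1,\dots,G\}$. Let $[a]_K\in\bA_g$ be the coefficient in $a$ of the monomial $\prod_{k>g}\psi^k_{r_k}$, written on the right, where $r_k=N-1$ for $k\in K$ and $r_k=N$ otherwise. Put
$$\pi_m(a)=\sum_{t=0}^m x^{-t-1}\binom mt^{-1}\sum_{|K|=t}[a]_K .$$
The \emph{$m$-truncation} of $\sigma\in\cL$ is $\sum_{t=0}^m\sigma_tx^{-t-1}$, where $\sigma_t=\Res(x^t\sigma)$.

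\begin{lem}\label{lem:trunc}
Fix $e$ and let $m\geq2e+2$. If $a\in I_G$ has degree $e+1+m(N-\frac12)$, then $\pi_m(a)$ is the $m$-truncation of an element of $\cS_e$.
\end{lem}

\begin{proof}
The degree of $a$ is at most $N(G-1)$. By proposition \ref{prop:classical}(2), we may assume that $a=\Res(bf_\pm h(\pm P))$ for a monomial $b\in\bA_G[x]$. Suppose that $\pi_m(a)\neq0$, and that $h_k\neq\Psi_k$ for exactly $i$ indices $k>g$. For each of them, $h_k$ contributes $\pm P$ or $P'$, and $b$ contains $\psi_N^k$ or $\psi_{N-1}^k$. Say that the latter occurs $j$ times. Then
$$\sum_{|K|=t}[a]_K=\binom{m-i}{t-j}\,n_{t-j}$$
for some $n\in(P,P')^i\cM$ of degree $e+j$. Thus $\delta+i(N-1)\leq e+i$. As $N\geq3$, we get $i\leq e-\delta$.

For $0\leq t\leq m$, the ratio $\binom{m-i}{t-j}/\binom mt$ is $t(t-1)\cdots(t-j+1)$ times a polynomial in $t$ of degree $i-j$. Now $((-\bd)^jn)_t=t(t-1)\cdots(t-j+1)\,n_{t-j}$, and the operator $-\bd x$ multiplies $\sigma_t$ by $t$. So $\pi_m(a)$ is the truncation of an element of $\sum_{k\leq i}\bd^k\cM$ of degree $e$.
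\end{proof}

\begin{lem}\label{lem:lift}
There is a linear map $\lambda:\cM\to\cL$, homogeneous of degree $-2s$, with the following properties.
\begin{enumerate}
\item $\Res\lambda(n)$ represents $\rho_g(n)$.
\item Let $n$ be homogeneous, and let $b$ be a homogeneous element of $\bA_g[x]$ or the operator $\bd P$. Then $\lambda(bn)-b\lambda(n)$ lies in $\bA_g[x]+\cS$. It lies in $\bA_g[x]$ if its degree is less than $\delta-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For homogeneous $n\in\cM$, let $n^{(m)}\in\cM_G$ be $n\Psi_{g+1}\cdots\Psi_G$, with $F_0$ replaced by its version in genus $G$. Choose a homogeneous representative $a_m(n)\in\bA_G$ of $\rho_G(n^{(m)})$. By (b) we can take it to be alternating under permutations of the last $m$ handles. Then $[a_m(n)]_K$ depends only on $|K|$. Put $\lambda_m(n)=\pi_m(a_m(n))$.

For two series of degree $e$, write $\equiv$ if their $m$-truncations differ by that of an element of $\cS_e$. By lemma \ref{lem:trunc}, for large $m$ the series $\lambda_m(n)$ is well defined up to $\equiv$, and $\lambda_m(bn)\equiv b\lambda_m(n)$ for $b\in\bA_g$. By (c), the coefficients of $\psi_N^{G+1}$ and of $\psi_{N-1}^{G+1}$ in $a_{m+1}(n)$ represent $\rho_G(n^{(m)})$ and $\rho_G((xn)^{(m)})$. Therefore
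\begin{equation}\label{eq:compat}
\lambda_{m+1}(n)\equiv\lambda_m(n),\qquad x\lambda_{m+1}(n)\equiv\lambda_m(xn).
\end{equation}

Since $\Gamma_k\Psi_k=0$, the element $\bd P(n^{(m)})$ is the sum of $(\bd Pn)^{(m)}$ and of the $m$ terms in which one factor $\Psi_k$ is replaced by $P\Psi_k'$. Apply $\rho_G$, which kills the total by (a). We have $\Psi_k'=\psi_{N-1}^k+\cdots$, where the other terms involve only $\psi^k_r$ with $r<N-1$. So by $\bA_G$-linearity, the $k$-th term has a representative which contributes to $[\,\cdot\,]_K$ only when $k\in K$. By (b) and (c), these representatives can be chosen so that for $|K|=t$ each contribution is $\lambda_{m-1}(Pn)_{t-1}$, for one admissible choice of $a_{m-1}(Pn)$. There are $t$ such contributions, so
\begin{equation}\label{eq:compat2}
\lambda_m(\bd Pn)\equiv\bd\lambda_{m-1}(Pn).
\end{equation}

The space $\cS_e$ is finite dimensional and independent of $m$. So the first relation in \eqref{eq:compat} gives a series $\lambda(n)\in x^{-1}\bA_g[[x^{-1}]]$ with $\lambda(n)\equiv\lambda_m(n)$ for all large $m$. Choose it on a homogeneous basis of $\cM$ and extend linearly. The relations above pass to the limit, again by finite dimensionality. Modulo polynomials, their error terms are $\bA_g[x]$-multiples of elements of the spaces $\cS_e$, differentiated at most once. These have degree at least $\delta-1$, which gives (2). Finally $[a_m(n)]_\emptyset$ represents $\rho_g(n)$ by (c), and $\Res\cS\subset I_g$. This gives (1).
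\end{proof}

\begin{lem}\label{lem:sat}
$\cS[1/P']\cap\cM[1/P]=\cS$.
\end{lem}

\begin{proof}
We may take $P,P'$ in place of $\beta_N,\beta_{N-1}$ as free generators of $\bB$. The operators $P^k\bd^k$ preserve $\cM$ and $(P,P')\cM$, and act on the quotient as $(P\bd)^k$. By \eqref{eq:ident}, $P\bd$ acts on $\cM^\pm/(P,P')\cM^\pm$ as $\pm\alpha_N$ plus a matrix not involving $\alpha_N$. So it is injective there.

It suffices to show that an element $\sigma=\sum_{i\leq k}\bd^in_i$ of $\cS\cap P'\cM[1/P]$ lies in $P'\cS$. We have $P^k\sigma\in\cM\cap P'\cM[1/P]=P'\cM$, which settles the case $k=0$. For $k>0$ it gives $P^k\bd^kn_k\in(P,P')\cM$. Hence $n_k=Pn'+P'n''$ with $n',n''\in\cM$. Then $\sigma-P'\bd^kn''$ lies in $\sum_{i<k}\bd^i\cM$, because $\bd(Pn')\in\cM$. We conclude by induction on $k$.
\end{proof}

\begin{prop}\label{prop:vanish}
$\lambda(\cM)\subset\bA_g[x]+\cS$.
\end{prop}

\begin{proof}
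Fix a sign and put $T=T_\pm$, which is a unit of $\cL$. Let $T_k,\bar T_k,T_k^0$ be obtained from $T$ by replacing its $k$-th factor by $\Psi_k,\bar\Psi_k,P$. Put $A_+=A-P'$ and $A_-=-A$. Then \eqref{eq:ident} gives
\begin{gather*}
P'T_k=\Psi_kT,\qquad P'\bar T_k=\bar\Psi_kT,\qquad P'T_k^0=PT\mp\Psi_k\bar T_k,\\
P\bd T=A_\pm T+\sum_k\big(P''T_k^0\pm\Psi_k'\bar T_k\mp\bar\Psi_k'T_k\big).
\end{gather*}
These identities have degree at most $\deg T+N$. By \eqref{eq:degT} and $s\geq N$, their images under $\lambda$ have degree at most $\delta-2$. So by lemma \ref{lem:lift}, the series $\lambda(T),\lambda(T_k),\lambda(\bar T_k),\lambda(T_k^0)$ satisfy the same identities modulo $\bA_g[x]$. Put $\varphi_0=\lambda(T)/T$. The first three identities show that $\lambda(n)-\varphi_0n\in\cR$ for $n=T_k,\bar T_k,T_k^0$. The last one then gives $T\varphi_0'\in\cR$.

By lemmas \ref{lem:M} and \ref{lem:lift}, for every $n\in\cM^\pm$ we have
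$$\lambda(n)-\varphi_0n\in\bA_g[x,1/P']\oplus\cS[1/P'].$$
The first component defines an $\bA_g[x]$-linear map $\cM^\pm\to\bA_g[x,1/P']/\bA_g[x]$. For any $\bB$-module $C$, taking the coefficient of $\prod_k\Psi_k\bar\Psi_k$ gives an isomorphism
\begin{equation}\label{eq:frob}
\Hom_{\bA_g[x]}(\cM^\pm,\bA_g[x]\otimes_\bB C)\cong\Hom_\bB(\cM^\pm,C),
\end{equation}
because an exterior algebra is a Frobenius algebra. As $\cM^\pm$ is free over $\bB$, this functor is exact in $C$. So our map lifts to a homogeneous $\bA_g[x]$-linear map $\mu:\cM^\pm\to\bA_g[x,1/P']$. By lemma \ref{lem:M}, $\mu$ is multiplication by $\mu(T)/T$. With $\varphi=\varphi_0+\mu(T)/T$ we obtain
\begin{equation}\label{eq:phi}
T\varphi'\in\cR,\qquad \lambda(n)-\varphi n\in\bA_g[x]+\cS[1/P']\quad\text{for all }n\in\cM^\pm .
\end{equation}

Apply $\bd P$ to the second relation and compare with the same relation for $\bd Pn$. This gives $Pn\varphi'\in\bA_g[x]+\cS[1/P']$. Also $Pn\varphi'\in\cR$, so $Pn\varphi'\in\bA_g[x]$. For $n$ in the $\bB$-basis of $\cM^\pm$, this element has degree less than $gN$, while $\prod_k\Psi_k\bar\Psi_k$ has degree $g(2N-1)$. By \eqref{eq:frob}, the map $n\mapsto Pn\varphi'$ is zero. So $\varphi$ does not depend on $x$. It has negative degree, hence $\varphi=0$.

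It follows that $\lambda(T)=-\mu(T)\in\cR$, and so $\lambda(T)\in\bA_g[x]$ by \eqref{eq:phi}. The elements $n\in\cM^\pm$ with $\lambda(n)\in\bA_g[x]+\cS$ thus form an $\bA_g[x]$-submodule which contains $T$ and is stable under $\bd P$. After inverting $P$ it becomes $\mathfrak af_\pm$, where $\mathfrak a\subset\bA_g[x,1/P]$ is an ideal stable under $\bd$. By lemma \ref{lem:M}, $\mathfrak a$ contains a power of $P'$. Differentiating repeatedly, we see that it contains $1$. So for every $n\in\cM^\pm$, the component of $\lambda(n)$ in $\cS[1/P']$ also lies in $\cM[1/P]$. By lemma \ref{lem:sat} it lies in $\cS$.
\end{proof}

\begin{thm}\label{thm:relations}
$\Res\cT_g\subset J_g$, for all $N\geq2$ and $g\geq1$.
\end{thm}

\begin{proof}
For $N\geq3$, lemma \ref{lem:lift}(1) and proposition \ref{prop:vanish} show that every $\rho_g$ is zero. This contradicts the choice of $s$.

Let $N=2$, so that $\Psi_k=\psi_2^k$ and $\bar\Psi_k=\bar\psi_2^k$. Take $g$ minimal with $\rho_g\neq0$. The equivariance (b) extends to $\mathrm{Sp}(2g,\CC)$ by Zariski density. Suppose that $h_g=\Psi_g$. By weights, $\rho_g(x^if_\pm h)$ is represented by $b\Psi_g$ with $b\in\bA_{g-1}$. If $g=1$ this is zero in $H_1=\CC$. If $g>1$, then $b\in I_{g-1}=\Res\cM_{g-1}$ by (c), so again $b\Psi_g\in I_g$.

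The span of the words is $\Lambda^*\CC^{2g}$ as a representation, by \eqref{eq:gen}. So $\rho_g$ kills the $\bA_g[x]$-submodule generated by its nontrivial summands. The quotient of $\cM^\pm$ by this submodule is generated by the classes $e_j$ of the words with $j$ factors $P$ and $g-j$ factors $\theta_k$. Modulo the generators of $\bA_g$, the identities \eqref{eq:ident} give
$$x^2e_0=2xe_1,\qquad \bd P(x^ie_j)=(1+i+2j)x^{i+1}e_j+2(g-j)x^ie_{j+1}.$$
By (a) and graded Nakayama, $\rho_g$ is determined by its values on $e_0$ and $xe_0$. These have degree at most $g+1-2s\leq g-3$. They restrict to zero when any one handle is removed, and $I_{g-1}$ is zero in degrees below $g-1$. So each monomial of a representative involves all $g$ handles, which is impossible in this degree. Hence $\rho_g=0$, a contradiction.
\end{proof}

\section{A presentation for $HF_g^*$}\label{sec:pres}

Let $J'\subset\bA_g[\kappa^{\pm1}]$ be the ideal generated by $\Res\cT_g$. Once $\kappa$ is inverted, $\cT_g$ is generated over $\bA_g[\kappa^{\pm1},x]$ by the $t_h$ and the $yt_h$. So $J'$ expresses that, for each word $h$, the series $Fh(y)$ and $\kappa^dF^{-1}h(-y)$ have the form $a+by$ and $a-by$, with $a,b$ polynomials in $x$. In other words, they are the two expansions at infinity of a regular function on the affine curve $y^2=P^2-4\kappa^N$.

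\begin{prop}\label{prop:hartogs}
There are series $\Phi^0_{r,l}\in\bA_g[\kappa][[\bv]]$ such that $\Phi_{r,l}\equiv\kappa^{Nl-rd}\,\Phi^0_{r,-l}$ modulo $J'$, coefficient by coefficient.
\end{prop}

\begin{proof}
By Krull's intersection theorem, it suffices to prove the congruence in each finite dimensional local quotient $R$ of $\bA_g[\kappa^{\pm1}]/J'$. Adjoin to $R$ the coefficients of $\bv-v$, truncated at an arbitrary order. Regard $z$ and the coefficients of $v$ as complex variables. We use holomorphic functions with values in $R$. Their zeros and multiplicities refer to the reduction modulo the maximal ideal, and simple zeros lift uniquely to $R$.

By \eqref{eq:gen} and the involution $y\mapsto-y$, the series $W$ is the expansion at the first point at infinity of a regular function on the curve over $R$. Its expansion at the second point is $\kappa^{-d}$ times a universal series over $\bA_g[\kappa]$. Substituting $y=u-\kappa^N/u$ in this regular function gives an entire function of $x$, again denoted by $W$. At a zero of $B$, this value of $y$ defines a point of the curve. Let $z$ range over a relatively compact annulus in $\CC^*$, and let $v$ be small. Then $B$ has $N$ zeros in a large fixed disc. Formula \eqref{eq:Phi} defines a holomorphic function $\Phi_r(z,v)$ where these zeros are simple. We show that it extends holomorphically to all $(z,v)$.

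Let $x_i$ be a simple zero, and put $w_i=W(x_i)/B'(x_i)^g$. Let $\bx_i\in R\otimes H^*(\Sigma)$ be the corresponding zero of $\mathbf P-\mathbf u-\kappa^N/\mathbf u$, where $\mathbf u=ze^{\bv'}$. We claim that
\begin{equation}\label{eq:abel}
dw_i=w_i\int_\Sigma\Big(\bx_i\frac{dz}z+(dv)(\bx_i)\Big).
\end{equation}
It is enough to check this on the dense set where $y\ne0$ at $x_i$. The equation \eqref{eq:F} for $F'/F$ and the identity \eqref{eq:gen} hold on the curve away from $y=0$, since they hold at both points at infinity. Near our point we thus have $F^{-1}=c\exp(-\int_\Sigma\mathbf G)$, where $c\in R$ and $\mathbf G$ is a local primitive of $\log\mathbf Y$. Put $\mathbf S(x)=\bv(x)+x\log z-\mathbf G(x)$. We choose the logarithms so that $\mathbf S'(\bx_i)=0$, and let $S$ be the $H^0$ component of $\mathbf S$. Then
$$W(x_i)=c\,y^g\int d\xi\,\exp\int_\Sigma\mathbf S(x_i+\bxi).$$
The exponent is quadratic in $\xi$. Completing the square gives
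$$W(x_i)=\pm c\,\big(yS''(x_i)\big)^g\exp\int_\Sigma\mathbf S(\bx_i).$$
Also $B'(x_i)=-yS''(x_i)$. So $w_i=\pm c\exp\int_\Sigma\mathbf S(\bx_i)$, and \eqref{eq:abel} follows because $\bx_i$ is a critical point of $\mathbf S$.

Now take a parameter value at which all zeros of $B$ have multiplicity at most $2$. Suppose that $x_1,x_2$ come together there. By \eqref{eq:abel}, $d(w_1w_2)=w_1w_2\vartheta$, where $\vartheta$ is a closed $1$-form which is a symmetric polynomial in $\bx_1,\bx_2$. Such a form is holomorphic near this parameter value. Hence $w_1w_2$ is a constant times $\exp\int\vartheta$, and is holomorphic too. By Weierstrass preparation, so is
$$\frac{W(x_1)W(x_2)}{B'(x_1)B'(x_2)}(x_1-x_2)^{2-2g}=w_1w_2\Big(\frac{B'(x_1)B'(x_2)}{(x_1-x_2)^2}\Big)^{g-1}.$$
Group the terms of \eqref{eq:Phi} according to how many zeros $K$ takes from each cluster of colliding zeros. A double cluster contained in $K$ contributes the holomorphic factor just displayed. The sum over the choices of one zero from a cluster is a contour integral of $W/B$ against the remaining factors. The factors joining different clusters are holomorphic and symmetric within each cluster. So each group of terms is holomorphic.

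The parameters for which $B$ has a triple zero form an analytic set of codimension at least $2$. Indeed, at each $x_0$ the $2$-jet of $u$ is a submersive function of $(z,v)$, since $\deg v\geq3$. A triple zero at $x_0$ leaves finitely many $2$-jets if $P(x_0)^2\neq4\kappa^N$. At the finitely many other points $x_0$, it leaves finitely many $1$-jets. By Hartogs' theorem, $\Phi_r$ is holomorphic everywhere.

Each Taylor coefficient of $\Phi_r$ at $v=0$ is therefore holomorphic on $\CC^*$. For large $z$, the points $(x_i,y)$ lie near the first point at infinity, and the Laurent expansion is $\sum\Phi_{r,l}z^{-l}$. For small $z$ they lie near the second one. Put $\tilde z=\kappa^N/z$, so that $B=P-\tilde ze^{-v'}-\kappa^Ne^{v'}/\tilde z$. The expansion there is $\kappa^{-rd}\sum\Phi^0_{r,l}\tilde z^{-l}$, with universal $\Phi^0_{r,l}\in\bA_g[\kappa][[\bv]]$. The two expansions coincide, and we compare the coefficients of $z^{-l}$.
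\end{proof}

\begin{thm}\label{thm:main}
Let $0<d<N$ be coprime and let $g\geq1$. Put $\kappa=(-1)^Nq$, and define $y$, $F$ and the words $h$ by \eqref{eq:F} and \eqref{eq:word}. Then the $U(N)$ Floer cohomology of $\Sigma_g\times S^1$ is
$$HF_g^*=\bA_g[q]\big/\big(q^N-1,\ \mathcal J\big),$$
where $\mathcal J$ is generated by the coefficients of the negative powers of $x$ in the series
$$Fh(y)+\kappa^dF^{-1}h(-y),\qquad\frac{Fh(y)-\kappa^dF^{-1}h(-y)}{y},$$
as $h$ runs over all words.
\end{thm}

\begin{proof}
Let $J''=J'\cap\bA_g[\kappa]$, a homogeneous ideal. By theorem \ref{thm:relations} and lemma \ref{lem:flat}, $J''\subset J_g$. By propositions \ref{prop:hartogs} and \ref{prop:classical}(1), the reduction of $J''$ modulo $\kappa$ contains $I_g$, which is the reduction of $J_g$. Since $V_g$ is torsion free, $J_g=J''+\kappa J_g$. By induction on the degree, $J_g=J''$. Finally, $J''$ and $\mathcal J$ agree once $q$ is inverted, and $HF_g^*=V_g/(q^N-1)$.
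\end{proof}

\begin{rem}
For $N=2$ and $q=1$, the generators of \cite{Mu} are $\alpha=2\alpha_2$ and $\beta=-4\beta_2$. Take $h=\theta_1\theta_2$ in genus $2$. The coefficient of $x^{-1}$ in the second series is $2(\alpha_2^2-\beta_2-2q)$. This is half of the relation $\alpha^2+\beta-8$ found there.
\end{rem}

\section{The spectrum of $HF_g^*$}

The ring $HF_g^*$ is a product of local artinian rings, one for each simultaneous eigenvalue of $q$, the $\alpha_r$ and the $\beta_r$. Given complex numbers $\beta_r$ and $q$ with $q^N=1$, let $C$ be the smooth projective model of the curve $y^2=P^2-4\kappa^N$. It is connected, since the right side is not a square. Let $\iota$ be its hyperelliptic involution, and let $\infty_+$ be the point at infinity where $y\sim x^N$.

\begin{cor}\label{cor:spec}
The numbers $(q,\alpha_r,\beta_r)$, with $q^N=1$, form a simultaneous eigenvalue on $HF_g^*$ if and only if $A\,dx/y=dF/F$ for a rational function $F$ on $C$ such that
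\begin{enumerate}
\item $F\sim x^d$ at $\infty_+$ and $F\cdot\iota^*F=\kappa^d$;
\item $y^{g-1}F$ has no poles over finite values of $x$.
\end{enumerate}
Every $F$ satisfying (1) and (2) arises in this way, for unique $\alpha_r$.
\end{cor}

\begin{proof}
A character kills the odd generators. So by theorem \ref{thm:main}, the condition is that $F$ satisfies (1) and that all the $Fy^j(P')^{g-j}$, $0\leq j\leq g$, lie in the coordinate ring $\CC[x,y]$. Where $y\neq0$, this agrees with (2). Let $x_0$ be a root of $y^2$ of multiplicity $n$. Then $P'$ vanishes to order $n-1$ at $x_0$.

If $n$ is odd, the point over $x_0$ is fixed by $\iota$, so $F$ is a unit there by (1). Both $y$ and $P'$ lie in the conductor, so both conditions hold.

If $n=2k$, then $F$ has orders $\pm m$ on the two branches. The local ring consists of the pairs of functions on the branches which agree modulo $(x-x_0)^k$. So it contains $Fy^g$ if and only if $kg-|m|\geq k$, which is (2). Since $2k-1\geq k$, it then contains the other products as well.

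Finally, let $F$ satisfy (1) and (2). Then $yF'/F$ is $\iota$-invariant and has no poles over finite $x$. So it is a polynomial with leading term $d\,x^{N-1}$, and this determines the $\alpha_r$.
\end{proof}

For $\tau^N=(-1)^N$, let $P_\tau$ be the Chebyshev polynomial defined by $P_\tau(w+\tau/w)=w^N+(\tau/w)^N$.

\begin{cor}\label{cor:cheb}
For each of the $N$ polynomials $P_\tau$, there are exactly $(2g-1)^{N-1}$ eigenvalues with $P=P_\tau$. They are indexed by integers $m_1,\dots,m_{N-1}$ with $|m_j|\leq g-1$, and correspond to
$$F=w^d\prod_{j=1}^{N-1}\Big(\frac{w-w_j}{w-\tau/w_j}\Big)^{m_j},\qquad x=w+\tau/w,\qquad w_j=\sqrt\tau\,e^{\pi ij/N}.$$
\end{cor}

\begin{proof}
The curve $C$ is the $w$-line, $\iota(w)=\tau/w$, and $y=w^N-(\tau/w)^N$ has simple zeros. Corollary \ref{cor:spec} allows exactly the divisors of the displayed functions. Their norm is $\tau^d\exp(2\pi i\sum jm_j/N)$. As $(N,d)=1$, this equals $\kappa^d$ for exactly one $\kappa$ with $\kappa^N=\tau^N$.
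\end{proof}

For $N=3$, the $P_\tau$ are the polynomials with $\beta_2^3=27$ and $\beta_3=0$. So this case of corollary \ref{cor:cheb} is the eigenvalue theorem of \cite{DIS}. However, the curve $C$ need not be rational.

\begin{ex}\label{ex:counter}
Let $N=3$, $d=1$ and $g\geq2$. Choose $a$ with $9a^2=\kappa$, and put $P=x^3-3a^2x+56a^3$. Then $y=(x-a)\tilde y$, where
$$\tilde y^2=(x+2a)(x^3-3a^2x+110a^3)=(x^2+ax+16a^2)^2-4\kappa(x-a)^2 .$$
So the function
$$F=\frac{x^2+ax+16a^2+\tilde y}{2(x-a)}$$
satisfies (1) and (2) of corollary \ref{cor:spec}. Differentiating $F+\iota^*F=x+2a+18a^2/(x-a)$ gives $A=(x-a)^2-18a^2$. Hence $\alpha_2=-2a$ and $\alpha_3=-16a^2$. For $q=1$ we obtain the eigenvalues
$$(\alpha_2,\alpha_3,\beta_2,\beta_3)=\Big(\pm\frac{2i}3,\ \frac{16}9,\ \frac13,\ \pm\frac{56i}{27}\Big).$$
For $d=2$, the function $Y/F$ gives the same values of $\beta_2$ and $\beta_3$. Since $\beta_3\neq0$, conjecture \ref{conj:DX} is false for every $g\geq2$.
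\end{ex}

\section{Conjecture}

Theorem \ref{thm:main} determines the local factors of $HF_g^*$, but we have not identified them geometrically. The following statement would extend the final conjecture of \cite{Mu}. Write $s^n\Sigma$ for the $n$-th symmetric product.

\begin{conj}
Consider an eigenvalue for which the affine curve $y^2=P^2-4\kappa^N$ has $k$ nodes and no other singularities. Let $\pm m_j$ be the orders of $F$ on the branches at the $j$-th node. Then the corresponding local factor of $HF_g^*$ is isomorphic, as a representation of $\mathrm{Sp}(2g,\ZZ)$, to
$$H^*\big(s^{g-1-|m_1|}\Sigma\times\cdots\times s^{g-1-|m_k|}\Sigma\times(\mathrm{Jac}\,\Sigma)^{N-1-k}\big).$$
\end{conj}

For $N=3$, $g=2$ and $q=1$, the conjecture assigns total dimension $64$ to the nine eigenvalues from corollary \ref{cor:cheb}, and $32$ to the two from example \ref{ex:counter}. The sum is $96=\dim H^*(\cN_2)$. This agrees with the rank three motivic decomposition of G\'omez and Lee \cite{GL}, which suggested looking for the additional eigenvalues.

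\end{document}
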